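\documentclass[a4paper]{amsart}
\usepackage[hmarginratio={1:1},lmargin=65pt,tmargin=60pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,booktabs}
\setlist[enumerate]{itemsep=0.1cm,label=\upshape(\alph*)}
\let\emph\relax
\DeclareTextFontCommand{\emph}{\bfseries\em}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\Sym{\mathfrak{S}}
\newcommand\Aff{\mathscr{A}}
\newcommand\Sch{\mathscr{S}}
\newcommand\Hec{\mathscr{H}}
\newcommand\Lus{\mathcal{L}}
\newcommand\IC{\mathrm{IC}}
\newcommand\pH{{}^{\mathsf p}\!H}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\rad{rad}
\DeclareMathOperator\soc{soc}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
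\newtheorem{Definition}[equation]{Definition}
\newtheorem{Notation}[equation]{Notation}
\newtheorem{Example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}

\begin{document}
\title{Extensions and Loewy lengths for Hecke algebras and symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Schur functor preserves first extension groups between simple modules for the Hecke algebras of the symmetric groups at complex roots of unity of order at least three. It follows that the KLR grading on their basic algebras is the radical grading. This determines their Ext-quivers and the Loewy layers of their projective modules, and proves Martin's conjecture for these algebras. We also show that Martin's conjecture is false for the symmetric groups themselves.
\end{abstract}

\subjclass[2020]{Primary 20C08, 20C30; Secondary 16G20, 20G43}
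\keywords{KLR algebras, Hecke and Schur algebras, Ext-quivers, Loewy length}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\emph{Cyclotomic KLR algebras} \cite{KL,Ro} are finite dimensional graded algebras that categorify highest weight modules. In affine type $A$ and level one they are the Hecke algebras of the symmetric groups at roots of unity, and the modular group algebras of these groups \cite{BK1,Ro}. They are graded cellular \cite{HM}, and over $\C$ their graded decomposition numbers are known \cite{LLT,Ar,BK2}.

\emph{Weighted KLRW algebras} \cite{We} are larger algebras from which the KLR algebras are cut out by an idempotent. Bowman \cite{Bo} and Mathas--Tubbenhauer \cite{MT1,MT2} use this truncation to transfer cellular structures to the KLR algebras. In type $A$ and level one the larger algebra is a $q$-Schur algebra, up to Morita equivalence, and truncation is the Schur functor. As is pointed out in \cite{MT2}, truncation kills some simple modules. This does no harm to cell filtrations or decomposition numbers. It can change the submodule structure, because two composition factors that were separated by a killed one may become neighbors.

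So cellularity does not say how the composition factors of a module are glued together, and two old questions remain. The first is the \emph{comparison problem}: does the Schur functor preserve $\Ext^{1}$ between simple modules? This was studied in \cite{KS,KN,DEN}. For symmetric groups in characteristic $p>2$ it is known for partitions with fewer than $p$ rows \cite{KS}, and an analog holds for Khovanov's arc algebras \cite{arc}. For the case of two equal simple modules see \cite{GKMM,Mo}. The second is \emph{Martin's conjecture} \cite{Mar}: in a block of a symmetric group of weight $w<p$, every indecomposable projective module has Loewy length $2w+1$. This is known for $w\leq 3$ \cite{Sc,Ta} and for Rouquier blocks \cite{CT}. To our knowledge, both questions were open in general even for Hecke algebras over $\C$.

Let $\Hec_{n}$ be the Hecke algebra of $\Sym_{n}$ at a complex root of unity of order $e\geq 3$. We prove the following.
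\begin{enumerate}[label=(\Alph*)]
\item The Schur functor preserves $\Ext^{1}$ between the simple modules that it does not kill (Theorem~\ref{T:Comparison}).
\item The basic algebra of $\Hec_{n}$ is generated in KLR degrees zero and one. Hence the LLT polynomials give the Ext-quiver of $\Hec_{n}$, which is bipartite, and all Loewy layers of the projective modules. In a block of weight $w$ the indecomposable projectives are rigid of Loewy length $2w+1$ (Theorem~\ref{T:Loewy}).
\item Martin's conjecture is false for symmetric groups. There are principal blocks of weight $w<p$ in which the Loewy length exceeds $2w+1$ by an arbitrarily large amount (Theorem~\ref{T:Martin}).
\end{enumerate}
There is no restriction on $n$ or $w$ in (A) and (B), and both fail for $e=2$.

The main new ingredient is Proposition~\ref{P:Pure}: every simple $\Hec_{n}$-module restricts to $\Hec_{e}$ as the direct sum of a projective and a semisimple module, and the same holds for weight spaces of simple modules of the $q$-Schur algebra. We deduce this from the relative hard Lefschetz theorem, using the quiver Schur algebras of Stroppel--Webster \cite{SW}. The passage from (A) to (B) uses the Koszulity of $q$-Schur algebras \cite{SVV,Mak}. Statement (C) rests on Williamson's torsion explosion \cite{Wi}, together with ideas of Andersen \cite{An}, Cline--Parshall--Scott \cite{CPS} and Irving \cite{Ir} that relate character formulas to extensions and Loewy lengths.

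We do not settle the comparison problem in positive characteristic or in higher levels.

\section{Tightly graded algebras}

\begin{Notation}
In this section algebras are finite dimensional and split over a field. Modules are finite dimensional left modules, and gradings are $\Z$-gradings. The \emph{Loewy length} of $M$ is the least $t$ with $\rad^{t}M=0$. A module is \emph{rigid} if its radical and socle filtrations agree.
\end{Notation}

\begin{Definition}
A graded algebra $B$ is \emph{positively graded} if $B_{<0}=0$ and $B_{0}$ is semisimple. It is \emph{tight} if, in addition, it is generated by $B_{0}$ and $B_{1}$. It is \emph{$m$-symmetric} if it has a nondegenerate trace form that vanishes outside of $B_{m}$.
\end{Definition}

If $B$ is positively graded, then $\rad B=B_{>0}$. Place the simple modules in degree zero. The groups $\Ext^{1}$ between them are dual to the components of $\rad B/\rad^{2}B$, so $B$ is tight if and only if these groups are concentrated in degree one. If $B$ is positively graded and $m$-symmetric, then $B_{>m}=0$, $\soc B=B_{m}$, and $B_{m}\cong B_{0}$ as $B_{0}$-bimodules.

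\begin{Lemma}\label{L:Tight}
Let $B$ be tight.
\begin{enumerate}
\item If $M$ is a graded module generated in degree zero, then $\rad^{j}M=M_{\geq j}$.
\item If $B$ is $m$-symmetric, then its indecomposable projective modules are rigid of Loewy length $m+1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $\rad^{j}B=B_{\geq j}$, which gives (a). In (b), $\soc^{j}B=(\rad^{j}B)^{\perp}=B_{\geq m+1-j}$, and $B_{m}f\neq 0$ for all nonzero idempotents $f\in B_{0}$.
\end{proof}

Let $\xi$ be an idempotent of an algebra $A$. We call an $A$-module $X$ \emph{singular} if $\xi X=0$, and \emph{reduced} if it has no nonzero singular submodule or quotient.

\begin{Lemma}\label{L:Truncation}
Let $L$ and $L'$ be nonsingular simple $A$-modules. The map
\[
\Ext^{1}_{A}(L,L')\longrightarrow\Ext^{1}_{\xi A\xi}(\xi L,\xi L')
\]
is injective. It is bijective if every reduced module $X$ for which $\xi X$ has length two has length two itself.
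\end{Lemma}

\begin{proof}
Truncation is an equivalence from the reduced $A$-modules to the $\xi A\xi$-modules. Its inverse sends $Y$ to the image $Y^{!*}$ of the natural map $A\xi\otimes_{\xi A\xi}Y\to\Hom_{\xi A\xi}(\xi A,Y)$. An extension of $L$ by $L'$ is reduced, so it splits if its truncation does. Conversely, an extension $0\to\xi L'\to Y\to\xi L\to 0$ gives nonzero maps $L'\to Y^{!*}\to L$ with composite zero. If $Y^{!*}$ has length two, they form a short exact sequence, which truncates to the given one.
\end{proof}

\begin{Definition}
A module is \emph{pure} if it is the direct sum of a projective module and a semisimple module.
\end{Definition}

The next lemma is in the spirit of the exactness criteria for the Frobenius functor in \cite{EO}.

\begin{Lemma}\label{L:Additive}
Let $B$ be self-injective and $x\in\rad^{2}B$. If $0\to Y'\to Y\to Y''\to 0$ is exact and $Y'$ and $Y''$ are pure, then $\dim xY=\dim xY'+\dim xY''$.
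\end{Lemma}

\begin{proof}
Write $Y'=P'\oplus N'$ and $Y''=P''\oplus N''$, with $P',P''$ projective and $N',N''$ semisimple. Since $P''$ is projective and $P'$ is injective, $Y\cong P'\oplus P''\oplus N$ for an extension $N$ of $N''$ by $N'$. The element $x$ kills $N$, $N'$ and $N''$.
\end{proof}

\begin{Lemma}\label{L:Lefschetz}
Let $Z$ be positively graded and $2$-symmetric, and let $z\in Z_{2}$. Let $M$ be a graded $Z$-module such that $z^{j}\colon M_{-j}\to M_{j}$ is bijective for all $j\geq 0$. Then $M$ is pure.
\end{Lemma}

\begin{proof}
As $z^{2}=0$, we have $M=M_{-1}\oplus M_{0}\oplus M_{1}$. The module $P=Z\otimes_{Z_{0}}M_{-1}$ is projective. Its socle is $P_{1}=Z_{2}\otimes_{Z_{0}}M_{-1}$, which has dimension $\dim M_{-1}=\dim M_{1}$. The action map $P\to M$ is surjective in degree one, because $zM_{-1}=M_{1}$. It is therefore bijective in degree one, so it is injective on $\soc P$, and hence injective. It splits since $Z$ is self-injective. Its cokernel is concentrated in degree zero, and so is semisimple.
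\end{proof}

\section{Reminders about quiver Schur algebras}

We collect the known results that we need for (A) and (B).

\begin{Notation}
Until Section~\ref{S:Counter} the ground field is $\C$ and, unless stated otherwise, $q$ is a primitive $e$th root of unity with $e\geq 3$. We use the cyclic quiver with vertex set $I=\Z/e\Z$. For a dimension vector $\beta$ let $|\beta|$ be the sum of its entries, and put $\delta=(1,\dots,1)$. All parts of a composition are positive.
\end{Notation}

\subsection{Quiver Schur algebras in a nutshell}

Let $E_{\beta}$ be the space of representations of the quiver on an $I$-graded vector space $V_{\beta}$ of dimension $\beta$. Let $G_{\beta}$ be the group of graded automorphisms of $V_{\beta}$.

A \emph{vector composition} of $\beta$ is a sequence $\mathbf{a}=(a_{1},\dots,a_{r})$ of nonzero dimension vectors with sum $\beta$. Its \emph{shape} is $(|a_{1}|,\dots,|a_{r}|)$. Consider the pairs $(x,F_{\bullet})$, where $x\in E_{\beta}$ and $F_{\bullet}$ is a graded flag with $\dim F_{j}/F_{j-1}=a_{j}$ and $xF_{j}\subset F_{j-1}$. They form a smooth variety that is projective over $E_{\beta}$. Let $\Lus_{\mathbf{a}}$ be the direct image of its constant perverse sheaf, and put $\Lus_{\beta}=\bigoplus_{\mathbf{a}}\Lus_{\mathbf{a}}$. The \emph{quiver Schur algebra} of \cite{SW} is the graded algebra
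\[
\Aff_{n}=\bigoplus_{|\beta|=n}\Ext^{*}_{G_{\beta}}(\Lus_{\beta},\Lus_{\beta}).
\]
For a composition $\alpha$ of $n$ let $1_{\alpha}$ be the projection onto the sum of the $\Lus_{\mathbf{a}}$ of shape $\alpha$. Put $\xi=1_{(1^{n})}$. Then $\xi\Aff_{n}\xi$ is the KLR algebra \cite{VV}.

By the decomposition theorem, $\Lus_{\beta}$ is a direct sum of shifts of simple perverse sheaves, which we call its \emph{constituents}. For a constituent $K$ and a complex $\mathcal{F}$ define the graded vector space
\[
[\mathcal{F}:K]=\bigoplus_{j\in\Z}\Hom\big(K,\pH^{j}\mathcal{F}\big).
\]
Up to shift, the graded simple $\Aff_{n}$-modules are the spaces $[\Lus_{\beta}:K]$; see \cite[\S8.6]{CG}.

We also need Lusztig's \emph{induction product} \cite[\S3]{Lu}. Let $E_{\gamma,\beta}$ be the variety of pairs $(x,F)$, where $x\in E_{\beta}$ and $F$ is an $x$-stable graded subspace of dimension $\gamma$. Let $\pi\colon E_{\gamma,\beta}\to E_{\beta}$ be the projection. If $K$ and $K'$ are constituents of $\Lus_{\gamma}$ and $\Lus_{\beta-\gamma}$, then
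\begin{equation}\label{E:Induction}
K*K'=\pi_{*}\big(K\mathbin{\tilde\boxtimes}K'\big).
\end{equation}
Here $K\mathbin{\tilde\boxtimes}K'$ is the simple perverse sheaf obtained from $K\boxtimes K'$ by smooth pullback along $(x,F)\mapsto(x|_{F},x|_{V_{\beta}/F})$. We have $\Lus_{\mathbf{a}}*\Lus_{\mathbf{b}}=\Lus_{\mathbf{ab}}$. So $*$ induces a map $\Aff_{m}\otimes\Aff_{n-m}\to\Aff_{n}$, which places diagrams side by side.

The basis theorem in \cite[\S3]{SW} shows that $\xi\Aff_{n}1_{\alpha}$ is generated, as a left $\xi\Aff_{n}\xi$-module, by the diagrams that split every thick string into thin strings. The first string can be split first. Together with the reflected statement this gives, for all compositions $\alpha$ of $n-m$,
\begin{equation}\label{E:Split}
\begin{aligned}
\xi\Aff_{n}1_{(m,\alpha)}&=\xi\Aff_{n}\cdot\big(1_{(1^{m})}\Aff_{m}1_{(m)}\otimes 1_{\alpha}\big),\\
1_{(m,\alpha)}\Aff_{n}\xi&=\big(1_{(m)}\Aff_{m}1_{(1^{m})}\otimes 1_{\alpha}\big)\cdot\Aff_{n}\xi.
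\end{aligned}
\end{equation}

\subsection{The cyclotomic quotient}

Draw a red $0$-string on the left of all diagrams, and kill the diagrams in which some string passes to its left. This defines the level one \emph{cyclotomic quiver Schur algebra} $\Sch_{n}$, a graded quotient of $\Aff_{n}$; see \cite[\S4]{SW}. The ideal is stable under adding strings on the right. So for each composition $\alpha$ of $n-m$ we have a homomorphism $\Sch_{m}\to\Sch_{n}$, $a\mapsto a\otimes 1_{\alpha}$.

\begin{Proposition}[{\cite[\S\S6--7]{SW}, \cite{SVV,Mak}}]\label{P:Known}
\leavevmode
\begin{enumerate}
\item The algebra $\xi\Sch_{n}\xi$ is the level one cyclotomic KLR algebra, and is isomorphic to $\Hec_{n}$.
\item There is an isomorphism $\Sch_{n}\cong\End_{\Hec_{n}}(\bigoplus_{\alpha}M^{\alpha})$ that sends $1_{\alpha}$ to the projection onto the permutation module $M^{\alpha}$.
\item The basic algebra of $\Sch_{n}$ is Koszul. In particular, it is tight.
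\end{enumerate}
\end{Proposition}

Some sources use signed permutation modules in (b), which only twists $\Hec_{n}$ by an automorphism. Basic algebras are always graded using the projective covers of the self-dual graded simple modules. On the geometric side this corresponds to using perverse constituents, so these basic algebras are positively graded.

By (b), the $\Sch_{n}$-modules are the polynomial representations of degree $n$ of quantum $GL_{n}$. The subspace $1_{\alpha}X$ is the $\alpha$-weight space of $X$, and $X\mapsto\xi X$ is the \emph{Schur functor}.

\subsection{Simple modules and blocks}\label{SS:Simples}

For a partition $\lambda$ of $n$ let $W(\lambda)$ be the Weyl module and $L(\lambda)$ its simple head. The graded decomposition numbers
\[
d_{\lambda\mu}(v)=[W(\lambda):L(\mu)]_{v}\in\delta_{\lambda\mu}+v\Z_{\geq 0}[v]
\]
are coefficients of the canonical basis of the Fock space \cite[\S7]{SW}. For $e$-restricted $\mu$ they are the polynomials of \cite{LLT}, up to conjugating the partitions.

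The module $L(\lambda)$ is nonsingular if and only if $\lambda$ is $e$-restricted, and the simple $\Hec_{n}$-modules are the corresponding $D_{\lambda}=\xi L(\lambda)$ \cite[\S4.3]{Do}. Let $P_{\lambda}$ be the projective cover of $D_{\lambda}$, and let $S_{\lambda}=\xi W(\lambda)$ be the Specht module.

Every partition can be written uniquely as $\lambda=\lambda^{0}+e\lambda^{1}$ with $\lambda^{0}$ $e$-restricted. We call $|\lambda^{1}|$ the \emph{depth} of $L(\lambda)$. Thus the singular simple modules are those of positive depth.

\begin{Lemma}\label{L:Depth}
Let $k\geq 1$ and $ek\leq n$, and put $\alpha=(e^{k-1},1^{n-ek})$.
\begin{enumerate}
\item If $N$ is simple of depth $k$, then $1_{(e,\alpha)}N\neq 0$.
\item If $N$ is simple of depth at least $k$, then $1_{(1^{e},\alpha)}N=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $N=L(\lambda)$. By Steinberg's tensor product theorem \cite[\S3.2]{Do}, the weights of $N$ are the sums $\eta+e\theta$, where $\eta$ is a weight of $L(\lambda^{0})$ and $\theta$ is a weight of the irreducible $GL_{n}(\C)$-module of highest weight $\lambda^{1}$. For (a) take $\theta=(1^{k},0,\dots)$ and $\eta=(0^{k},1^{n-ek},0,\dots)$. For (b) note that the entries of $\eta$ and $\theta$ are nonnegative, so $\eta+e\theta=(1^{e},\alpha)$ forces $|\theta|\leq k-1$.
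\end{proof}

A block of $\Hec_{n}$ of weight $w$ is $2w$-symmetric \cite[Corollary 6.18]{HM}, and hence so is its basic algebra. All blocks of $\Hec_{e}$ are semisimple except for the block of dimension vector $\delta$. That block has weight one and contains the one dimensional modules. Its basic algebra $Z$ is the Brauer tree algebra of a line with $e-1$ edges and no exceptional vertex \cite{Un}. Since $e\geq 3$, all indecomposable projective $Z$-modules have Loewy length three, so
\begin{equation}\label{E:Socle}
\soc Z=\rad^{2}Z.
\end{equation}
This is the only place where the proof of (A) needs $e\neq 2$.

\section{The strategy}

\begin{Example}\label{E:Small}
Let $n=e$. The nonsemisimple block of $\Sch_{e}$ has the doubled line
\[
0\rightleftarrows 1\rightleftarrows 2\rightleftarrows\dots\rightleftarrows e-1
\]
as its quiver, and the Schur functor deletes the vertex $0$. The path $1\to 0\to 1$ survives in $\Hec_{e}$, where it could be a new generator. For $e\geq 3$ it is not, because it is a multiple of $1\to 2\to 1$. For $e=2$ there is no vertex $2$, and the path generates $\Hec_{2}\cong\C[y]/(y^{2})$.
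\end{Example}

\begin{Remark}
The proof of (A) reduces the general case to Example~\ref{E:Small}.
\begin{enumerate}
\item An extension that exists only after truncation comes from a reduced module $X$ with two nonsingular composition factors and some singular ones.
\item A singular factor of least depth is visible in a weight space $1_{(e,\alpha)}X$. The dimension of this space is the rank of $1\to 0\to 1$ on a certain $\Hec_{e}$-module.
\item This $\Hec_{e}$-module is an extension of two pure modules, by the relative hard Lefschetz theorem. So the rank is additive, and there is no room for the singular factor.
\end{enumerate}
For (C) we follow a chain of $w$ inclusions of standard objects inside a projective module. In characteristic zero each inclusion moves one step down the radical filtration. When the Kazhdan--Lusztig formula fails, some inclusion has to move at least two steps.
\end{Remark}

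\section{The Loewy structure}

\subsection{Hecke algebras}

The following theorem is proved in Section~\ref{S:Proof}.

\begin{Theorem}\label{T:Comparison}
Let $q\in\C$ be a primitive $e$th root of unity with $e\geq 3$. For all $e$-restricted partitions $\lambda$ and $\mu$ of $n$, the Schur functor induces an isomorphism
\[
\Ext^{1}_{\Sch_{n}}\big(L(\lambda),L(\mu)\big)\xrightarrow{\ \cong\ }\Ext^{1}_{\Hec_{n}}(D_{\lambda},D_{\mu}).
\]
\end{Theorem}

We write $[v^{j}]f$ for the coefficient of $v^{j}$ in $f$.

\begin{Theorem}\label{T:Loewy}
Keep the assumptions of Theorem~\ref{T:Comparison}.
\begin{enumerate}
\item The basic algebra of $\Hec_{n}$ is tight for the KLR grading.
\item We have $\dim\Ext^{1}_{\Hec_{n}}(D_{\lambda},D_{\mu})=[v]\big(d_{\lambda\mu}(v)+d_{\mu\lambda}(v)\big)$, and the Ext-quiver of $\Hec_{n}$ is bipartite.
\item If $D_{\lambda}$ lies in a block of weight $w$, then $P_{\lambda}$ is rigid of Loewy length $2w+1$.
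\item For all $j\geq 0$ we have
\begin{align*}
[\rad^{j}P_{\lambda}/\rad^{j+1}P_{\lambda}:D_{\mu}]&=[v^{j}]\sum_{\nu\vdash n}d_{\nu\lambda}(v)d_{\nu\mu}(v),\\
[\rad^{j}S_{\lambda}/\rad^{j+1}S_{\lambda}:D_{\mu}]&=[v^{j}]\,d_{\lambda\mu}(v).
\end{align*}
\end{enumerate}
\end{Theorem}

\begin{proof}
The Schur functor is graded, so the isomorphism in Theorem~\ref{T:Comparison} is homogeneous. Its source is concentrated in degree one by Proposition~\ref{P:Known}(c). Hence so is its target, and (a) follows. Part (c) is now Lemma~\ref{L:Tight}(b).

The module $P_{\lambda}$ is the truncation of the projective cover of $L(\lambda)$. By graded BGG reciprocity, $[P_{\lambda}:D_{\mu}]_{v}=\sum_{\nu}d_{\nu\lambda}(v)d_{\nu\mu}(v)$. Moreover, $S_{\lambda}$ is a graded quotient of $P_{\lambda}$ with $[S_{\lambda}:D_{\mu}]_{v}=d_{\lambda\mu}(v)$. So Lemma~\ref{L:Tight}(a) gives (d). The case $j=1$ of (d) is the formula in (b).

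Finally, for a residue sequence $\mathbf{i}\in I^{n}$ put $\sigma(\mathbf{i})=\#\{r<s\mid i_{s}=i_{r}+1\}$. A KLR generator has odd degree exactly when it crosses two strings with adjacent residues. As $e\geq 3$, such a crossing changes $\sigma$ by one, and the other generators preserve $\sigma$. So every graded module is the direct sum of two submodules, according to the parity of the degree plus $\sigma$. In particular, each self-dual simple module has a parity. A nonsplit extension of degree one can only join simple modules of opposite parities.
\end{proof}

\begin{Example}
Let $e=3$ and $n=6$. The principal block has weight two, and its simple modules, named by their dimensions, are $1$, $1'$, $6$, $4$ and $4'$. The Ext-quiver joins each of $1,1',6$ to each of $4,4'$. The projective cover of $1$ has the five Loewy layers
\[
1\quad\big|\quad 4,4'\quad\big|\quad 1,1,1',6\quad\big|\quad 4,4'\quad\big|\quad 1.
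\]
\end{Example}

\begin{Remark}
Example~\ref{E:Small} shows that both theorems fail for $e=2$. The types considered in \cite{MT2} behave like $e=2$. Indeed, let a double edge point from $j$ to the short root $i$. The cyclotomic KLR algebra for $\Lambda_{j}$ and $\alpha_{i}+\alpha_{j}$ is then $\C[y]/(y^{2})$. Its simple module has a self-extension, which cannot come from any quasi-hereditary algebra.
\end{Remark}

\subsection{Symmetric groups}

For a $p$-regular partition $\lambda$ let $D^{\lambda}$ be the simple $\F_{p}\Sym_{n}$-module in James' labeling. The following theorem is proved in Section~\ref{S:Counter}.

\begin{Theorem}\label{T:Martin}
For every $r\geq 1$ there exist a prime $p$ and an integer $M$ with the following properties. We have $w=\binom{M}{2}<p$, and for
\[
\lambda=\big((M-1)p,\dots,2p,p\big)
\]
the projective cover of the $\F_{p}\Sym_{pw}$-module $D^{\lambda}$ has Loewy length at least $2w+2r+1$.
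\end{Theorem}

The partition $\lambda$ has empty $p$-core. So $D^{\lambda}$ lies in the principal block, which has weight $w$ and abelian defect groups, and Martin's conjecture fails for this block. By Theorem~\ref{T:Loewy}(c), the corresponding block of the complex Hecke algebra with $e=p$ has Loewy length exactly $2w+1$.

\section{Proof of the comparison theorem}\label{S:Proof}

Let $n\geq e$ and let $\alpha$ be a composition of $n-e$. For every $\Sch_{n}$-module $X$, the weight space $1_{(1^{e},\alpha)}X$ is an $\Hec_{e}$-module via $a\mapsto a\otimes 1_{\alpha}$. This defines an exact functor.

\begin{Proposition}\label{P:Pure}
If $L$ is a simple $\Sch_{n}$-module, then the $\Hec_{e}$-module $1_{(1^{e},\alpha)}L$ is pure.
\end{Proposition}

\begin{proof}
Write $L=[\Lus_{\beta}:K]$. We only need to consider the summand of $1_{(1^{e},\alpha)}L$ in the block $\delta$, since the other blocks of $\Hec_{e}$ are semisimple. Let $\Lus^{\mathrm{thin}}$ be the sum of the $\Lus_{\mathbf{a}}$ over the vector compositions $\mathbf{a}$ of $\delta$ of shape $(1^{e})$. The summand in question is
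\[
\bigoplus_{\mathbf{b}}\,[\Lus^{\mathrm{thin}}*\Lus_{\mathbf{b}}:K],
\]
where $\mathbf{b}$ runs over the vector compositions of $\beta-\delta$ of shape $\alpha$. The action is through the first factor of the product. Decomposing each $\Lus_{\mathbf{b}}$ into shifted constituents therefore writes this module as a direct sum of shifts of modules $[\Lus^{\mathrm{thin}}*K':K]$, with $K'$ simple perverse. It suffices to show that each of these is pure.

Let $K_{1},\dots,K_{t}$ be the distinct constituents of $\Lus^{\mathrm{thin}}$. The basic algebra $Z$ of the block is a graded quotient of $\Ext^{*}_{G_{\delta}}(\bigoplus_{a}K_{a},\bigoplus_{a}K_{a})$. Under Morita equivalence, $[\Lus^{\mathrm{thin}}*K':K]$ corresponds to the graded $Z$-module
\[
Y=\bigoplus_{a=1}^{t}\,[K_{a}*K':K],\qquad
Y_{j}=\bigoplus_{a=1}^{t}\Hom\big(K,\pH^{j}(K_{a}*K')\big).
\]

Let $z\in H^{2}_{G_{\delta}}(\mathrm{pt})$ be the first Chern class of the character $(\det V_{\delta})^{-1}$. It defines an element of $Z_{2}$, which is the sum of the dots up to sign. On $K_{a}*K'$, written as in \eqref{E:Induction}, it acts by the first Chern class of the line bundle $(\det F)^{-1}$ on $E_{\delta,\beta}$. This line bundle is $\pi$-ample, because $E_{\delta,\beta}$ is closed in the product of $E_{\beta}$ with the projective spaces of lines in the graded pieces of $V_{\beta}$.

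The perverse sheaf $K_{a}\mathbin{\tilde\boxtimes}K'$ is simple and of geometric origin. By the relative hard Lefschetz theorem \cite[Th\'eor\`eme 6.2.10]{BBD}, the map
\[
z^{j}\colon\pH^{-j}(K_{a}*K')\longrightarrow\pH^{j}(K_{a}*K')
\]
is an isomorphism for all $j\geq 0$. Hence $z^{j}\colon Y_{-j}\to Y_{j}$ is bijective. The algebra $Z$ is positively graded and $2$-symmetric, so $Y$ is pure by Lemma~\ref{L:Lefschetz}.
\end{proof}

\begin{Lemma}\label{L:Rank}
There is an element $x\in\rad^{2}\Hec_{e}$ such that, for all reduced $\Sch_{n}$-modules $X$ and all compositions $\alpha$ of $n-e$,
\[
\dim 1_{(e,\alpha)}X=\dim\big(x\cdot 1_{(1^{e},\alpha)}X\big).
\]
\end{Lemma}

\begin{proof}
The module $M^{(e)}$ is one dimensional, so it occurs exactly once in the head and once in the socle of the symmetric algebra $M^{(1^{e})}=\Hec_{e}$. By Proposition~\ref{P:Known}(b), there are nonzero elements $s$ and $m$ with
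\[
1_{(1^{e})}\Sch_{e}1_{(e)}=\C s,\qquad 1_{(e)}\Sch_{e}1_{(1^{e})}=\C m.
\]
Put $x=sm$. It spans a one dimensional two-sided ideal in the block $\delta$ of $\Hec_{e}$. So it lies in the socle of that block, and $x\in\rad^{2}\Hec_{e}$ by \eqref{E:Socle}.

Since $X$ has no nonzero singular quotient, $X=\Sch_{n}\xi X$. The second identity in \eqref{E:Split} then shows that
\[
m\otimes 1_{\alpha}\colon 1_{(1^{e},\alpha)}X\longrightarrow 1_{(e,\alpha)}X
\]
is surjective. Next, suppose that $s\otimes 1_{\alpha}$ kills $u\in 1_{(e,\alpha)}X$. The first identity in \eqref{E:Split} gives $\xi\Sch_{n}u=0$. So $\Sch_{n}u$ is a singular submodule of $X$, and $u=0$. Therefore $s\otimes 1_{\alpha}$ maps $1_{(e,\alpha)}X$ isomorphically onto $x\cdot 1_{(1^{e},\alpha)}X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Comparison}]
Let $X$ be a reduced $\Sch_{n}$-module such that $\xi X$ has length two. Then $X$ has exactly two nonsingular composition factors $L$ and $L'$, counted with multiplicity. By Lemma~\ref{L:Truncation} it suffices to show that $X$ has no singular composition factor.

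Suppose that it has one. Let $k\geq 1$ be the least depth of a singular composition factor of $X$, and put $\alpha=(e^{k-1},1^{n-ek})$. By Lemma~\ref{L:Depth}(a),
\begin{equation}\label{E:Strict}
\dim 1_{(e,\alpha)}X>\dim 1_{(e,\alpha)}L+\dim 1_{(e,\alpha)}L'.
\end{equation}
By Lemma~\ref{L:Depth}(b), the idempotent $1_{(1^{e},\alpha)}$ kills all singular composition factors of $X$. Applying it to a composition series gives, after possibly swapping $L$ and $L'$, an exact sequence of $\Hec_{e}$-modules
\[
0\longrightarrow 1_{(1^{e},\alpha)}L'\longrightarrow 1_{(1^{e},\alpha)}X\longrightarrow 1_{(1^{e},\alpha)}L\longrightarrow 0.
\]
The outer terms are pure by Proposition~\ref{P:Pure}. By Lemma~\ref{L:Additive}, the rank of $x$ is additive on this sequence. The modules $X$, $L$ and $L'$ are reduced, so Lemma~\ref{L:Rank} turns this into
\[
\dim 1_{(e,\alpha)}X=\dim 1_{(e,\alpha)}L+\dim 1_{(e,\alpha)}L'.
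\]
This contradicts \eqref{E:Strict}.
\end{proof}

\section{Proof of the failure of Martin's conjecture}\label{S:Counter}

\subsection{Perverse sheaves on flag varieties}

Let $\mathcal{B}_{M}$ be the flag variety of $GL_{M}(\C)$, and let $\mathcal{P}_{M}$ be the category of perverse sheaves on it with coefficients in $\F_{p}$ that are constructible along the Schubert cells. This is a highest weight category with poset $\Sym_{M}$, and Verdier duality fixes its simple objects. We write $\IC_{u}$, $\Delta_{u}$, $\nabla_{u}$, $\mathcal{Q}_{u}$ and $\mathcal{T}_{u}$ for its simple, standard, costandard, indecomposable projective and indecomposable tilting objects. The longest element $w_{0}$ has length $w=\binom{M}{2}$.

We use the following results. The first two are from \cite[\S2]{BBM}; see \cite{AR} for modular coefficients.
\begin{enumerate}[label=(P\arabic*)]
\item If $s$ is a simple reflection and $u<us$, then $\Delta_{u}$ embeds in $\Delta_{us}$. The socle of $\Delta_{w_{0}}$ is $\IC_{1}$, and $[\Delta_{w_{0}}:\IC_{1}]=1$.
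\item The Radon transform is an equivalence between the tilting objects and the projective objects of $\mathcal{P}_{M}$. It sends $\mathcal{T}_{w_{0}}$ to $\mathcal{Q}_{1}$.
\item There is a constant $c>1$ such that, for infinitely many $N$, there is a prime $p>c^{N}$ for which the $p$-canonical basis of $\Sym_{N}$ differs from the Kazhdan--Lusztig basis \cite{Wi}.
\end{enumerate}
For $N$ and $p$ as in (P3), some simple object of $\mathcal{P}_{N}$ is not a parity complex in the sense of \cite{JMW}. Otherwise the simple objects would be the indecomposable parity sheaves, and their characters would satisfy the conditions that define the Kazhdan--Lusztig basis.

The next lemma is a geometric form of the criterion in \cite{An,CPS}.

\begin{Lemma}\label{L:Gap}
Let $y\in\Sym_{N}$ be minimal such that $\IC_{y}$ is not a parity complex. Let $s$ be a simple reflection with $ys<y$. Then $\Ext^{1}(\IC_{y},\IC_{ys})=0$.
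\end{Lemma}

\begin{proof}
Let $\varpi$ be the $\mathbb{P}^{1}$-bundle from $\mathcal{B}_{N}$ to the partial flag variety for $s$. Then $\IC_{y}=\varpi^{*}J[1]=\varpi^{!}J[-1]$ for a self-dual simple perverse sheaf $J$. Put $K=\varpi_{*}\IC_{ys}$. By duality and adjunction,
\[
\Ext^{1}(\IC_{y},\IC_{ys})\cong\Ext^{1}(\IC_{ys},\IC_{y})=\Hom(\IC_{ys},\varpi^{!}J)\cong\Hom(K,J).
\]

The support of $\IC_{ys}$ is not a union of fibers of $\varpi$, so no nonzero subobject or quotient of $\IC_{ys}$ is a pullback. Hence $\pH^{\pm 1}K=0$ by \cite[\S4.2.6]{BBD}, and $K$ is perverse. It is self-dual and has the same support as $J$. It has rank one on the open cell of this support, because $\varpi$ maps the cell of $ys$ isomorphically onto that cell.

Suppose that there is a nonzero map $K\to J$. It is surjective, and its dual $J\to K$ is injective. Both are isomorphisms on the open cell, so the composite $J\to K\to J$ is nonzero. Thus $J$ is a summand of $K$, and $\IC_{y}$ is a summand of $\varpi^{*}\varpi_{*}\IC_{ys}[1]$. Now $\IC_{ys}$ is a parity complex by the minimality of $y$. The functors $\varpi_{*}$ and $\varpi^{*}$ preserve parity complexes, as does taking summands \cite[\S4.1]{JMW}. So $\IC_{y}$ is a parity complex, a contradiction.
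\end{proof}

\begin{Lemma}\label{L:Long}
Let $N$ and $p$ be as in \textup{(P3)}, and let $M=rN$. Then $\IC_{1}$ is a composition factor of $\rad^{2w+2r}\mathcal{Q}_{1}$ in $\mathcal{P}_{M}$.
\end{Lemma}

\begin{proof}
Take $y$ and $s$ as in Lemma~\ref{L:Gap}. Extend a reduced word for $ys$, followed by $s$, to a reduced word for the longest element of $\Sym_{N}$. Write down this word in each factor of $\Sym_{N}^{r}\subset\Sym_{M}$ in turn, and extend the result to a reduced word for $w_{0}$. Let $1=u_{0}<u_{1}<\dots<u_{w}=w_{0}$ be the products of its initial segments.

For each $a\in\{0,\dots,r-1\}$ there is an index $j$ such that $\IC_{u_{j}}$ and $\IC_{u_{j-1}}$ are supported on a closed subvariety $\mathcal{B}_{N}^{a}\times\mathcal{B}_{N}$ of $\mathcal{B}_{M}$, where they are the exterior products of the constant perverse sheaf with $\IC_{y}$ and $\IC_{ys}$. We have $\Ext^{i}(\IC_{y},\IC_{ys})=0$ for $i\leq 1$. So the K\"unneth formula gives $\Ext^{1}(\IC_{u_{j}},\IC_{u_{j-1}})=0$ for these $r$ indices.

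By (P1), $\Delta_{u_{j-1}}\subset\rad\Delta_{u_{j}}$ for all $j$. For the $r$ special indices, the simple head $\IC_{u_{j-1}}$ of $\Delta_{u_{j-1}}$ does not occur in $\rad\Delta_{u_{j}}/\rad^{2}\Delta_{u_{j}}$. For these indices, therefore, $\Delta_{u_{j-1}}\subset\rad^{2}\Delta_{u_{j}}$. With $t=w+r$ we obtain
\begin{equation}\label{E:Chain}
\IC_{1}=\Delta_{1}\subset\rad^{t}\Delta_{w_{0}}.
\end{equation}

We now double this bound, as in \cite{Ir}. Dual objects have the same Loewy length, so $\rad^{t}\nabla_{w_{0}}$ is nonzero and contains the socle $\IC_{w_{0}}$. By (P1), $\nabla_{w_{0}}$ is a quotient of $\mathcal{Q}_{1}$. Hence $\IC_{w_{0}}$ is a composition factor of $\rad^{t}\mathcal{Q}_{1}$.

On the other hand, $\Delta_{w_{0}}$ is the projective cover of $\IC_{w_{0}}$. By (P1) and BGG reciprocity it occurs exactly once in a standard filtration of $\mathcal{Q}_{1}$. So $\Hom(\Delta_{w_{0}},\mathcal{Q}_{1})$ is one dimensional, and it is spanned by an embedding. The image of this embedding must lie in $\rad^{t}\mathcal{Q}_{1}$. Now \eqref{E:Chain} gives $\IC_{1}\subset\rad^{2t}\mathcal{Q}_{1}$.
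\end{proof}

\subsection{Back to symmetric groups}

Let $p>M$, let $G$ be the algebraic group $SL_{M}$ over $\F_{p}$, and let $V$ be its natural module. Put $\rho=(M-1,\dots,1,0)$. The weights
\[
\lambda_{u}=(p-1)\rho+u\rho,\qquad u\in\Sym_{M},
\]
are partitions of $n=pw$ with fewer than $p$ rows. The largest of them is $p\rho$. We need two more known results.
\begin{enumerate}[label=(P\arabic*),start=4]
\item Take the category of $G$-modules whose composition factors have highest weights strongly linked below $p\rho$. Its quotient by the simple modules with highest weights other than the $\lambda_{u}$ is Soergel's modular category $\mathcal{O}$ \cite{So}. It is equivalent to $\mathcal{P}_{M}$ as a highest weight category \cite[Theorem 2.4]{AR}.
\item The map $\F_{p}\Sym_{n}\to\End_{G}(V^{\otimes n})$ is surjective \cite{DP}. If $\lambda$ is a $p$-regular partition of $n$ with at most $M$ rows, then the indecomposable tilting module $T(\lambda)$ is a summand of $V^{\otimes n}$, and the corresponding simple $\End_{G}(V^{\otimes n})$-module is $D^{\lambda}$ \cite[\S4]{Er}.
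\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{T:Martin}]
Fix $r$. By (P3) we can choose $N$ and $p$ such that $M=rN$ satisfies $M<p$ and $w=\binom{M}{2}<p$. Put
\[
\mathcal{E}=\End_{\mathcal{P}_{M}}\Big(\bigoplus_{u}\mathcal{T}_{u}\Big),
\]
and let $f\in\mathcal{E}$ be the projection onto $\mathcal{T}_{w_{0}}$. By (P2), $\mathcal{E}$ is also the endomorphism algebra of $\bigoplus_{u}\mathcal{Q}_{u}$, with $f$ the projection onto $\mathcal{Q}_{1}$. So Lemma~\ref{L:Long} says that
\[
f(\rad^{2w+2r}\mathcal{E})f\neq 0.
\]

A highest weight quotient functor sends the indecomposable tilting objects whose highest weights survive to the indecomposable tilting objects of the quotient, and it is full on tilting objects \cite[Appendix A3--A4]{Do}. By (P4), $\mathcal{E}$ is therefore a quotient of $\End_{G}(\bigoplus_{u}T(\lambda_{u}))$, and $f$ is the image of the projection onto $T(p\rho)$. By (P5), this last algebra is an idempotent truncation of a quotient of $\F_{p}\Sym_{n}$.

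A surjection of finite dimensional algebras maps the radical onto the radical, and $\rad(gAg)=g(\rad A)g$ for every idempotent $g$ of such an algebra $A$. Lift the projection of $V^{\otimes n}$ onto $T(p\rho)$ to a primitive idempotent $\tilde f$ of $\F_{p}\Sym_{n}$. It follows that
\[
\tilde f(\rad^{2w+2r}\F_{p}\Sym_{n})\tilde f\neq 0.
\]
By (P5), $\F_{p}\Sym_{n}\tilde f$ is the projective cover of $D^{p\rho}$. Its Loewy length is thus at least $2w+2r+1$.
\end{proof}

\section{Table of notation and central concepts}

\begin{center}
\begin{tabular}{llp{7.2cm}}
\toprule
Name & Symbol & Description\\
\midrule
Tight & & Positively graded and generated in degrees $0,1$\\
Singular, reduced & & Killed by $\xi$; without singular submodules or quotients\\
Pure & & Projective plus semisimple\\
\midrule
Quiver Schur algebra & $\Aff_{n}$ & The Ext algebra of the complexes $\Lus_{\beta}$\\
Its cyclotomic quotient & $\Sch_{n}$ & A graded $q$-Schur algebra\\
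Hecke algebra & $\Hec_{n}$ & The level one KLR algebra $\xi\Sch_{n}\xi$\\
Weight idempotents & $1_{\alpha}$, $\xi$ & Indexed by compositions, with $\xi=1_{(1^{n})}$\\
Weight one block & $Z$ & Basic algebra of the block $\delta$ of $\Hec_{e}$\\
Modules for $\Sch_{n}$ & $L(\lambda)$, $W(\lambda)$ & Simple and Weyl modules\\
Modules for $\Hec_{n}$ & $D_{\lambda}$, $S_{\lambda}$, $P_{\lambda}$ & Simple, Specht and projective modules\\
Depth & $|\lambda^{1}|$ & See Section~\ref{SS:Simples}\\
\midrule
Modular category $\mathcal{O}$ & $\mathcal{P}_{M}$ & Perverse $\F_{p}$-sheaves on the flag variety\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
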